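\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,times}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Qp}{{\mathbb Q}^{+}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\del}{\delta}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Common values with prescribed multiplicities]
{Common values of $\phi$ and $\sigma$ with prescribed multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for all $l\ge2$ and $k\ge1$ there is an integer $n$ for which
$\phi(a)=n$ has exactly $l$ solutions and $\sigma(b)=n$ has exactly $k$
solutions. This proves a conjecture of Ford, Luca and Pomerance, the joint
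form of two conjectures of Sierpi\'nski. Moreover, for each pair $l,k$ and
all large $x$ there are at least $x/(\log x)^C$ such integers $n\le x$, where
$C$ is an absolute constant. This is best possible apart from the value of
$C$. The integers are constructed from cycles in a graph of shifted primes,
using a theorem of Maynard on primes in progressions to large moduli.
\end{abstract}

\subjclass[2020]{11A25, 11N36, 11N64}

\maketitle

\section{Introduction}\label{sec:intro}

Let $A(n)$ and $B(n)$ denote the numbers of preimages of $n$ under Euler's
function $\phi$ and under the sum-of-divisors function $\sigma$. In the 1950s,
Sierpi\'nski conjectured that $A$ takes every value $l\ge2$ and that $B$ takes
every value $k\ge1$, and Erd\H os conjectured that $A(n)$ and $B(n)$ are
simultaneously positive for infinitely many $n$. The first statement was proved
by Ford \cite{F99}, the second by Ford and Konyagin \cite{FK}, and the third by
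Ford, Luca and Pomerance \cite{FLP}. The last paper ends with the conjecture
that the two multiplicities can be prescribed independently: for all $l\ge2$
and $k\ge1$, some $n$ has $A(n)=l$ and $B(n)=k$ \cite[Conjecture 1]{FLP}.
It is reported there that Schinzel deduced this from Hypothesis H. The case
$l=1$ is omitted because Carmichael's conjecture asserts that $A(n)$ is never 1.

The construction in \cite{FLP} does not give such control. In its main case it
multiplies together a very large number of smooth shifted primes, and it
provides only lower bounds for $A(n)$ and $B(n)$. It also produces few
integers. The count of common values up to $x$ obtained in \cite{FLP} is
$\exp((\log\log x)^\alpha)$ for some $\alpha>0$, and Garaev \cite{Ga} showed that
every $\alpha$ is admissible. By contrast, Ford and Pollack \cite{FP1} deduced
from a strong uniform version of the prime $k$-tuples conjecture that there are
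$x/(\log x)^{1+o(1)}$ common values up to $x$. They also proved unconditionally
that almost no values of $\phi$ are values of $\sigma$ \cite{FP2}.

In this paper we prove the conjecture of Ford, Luca and Pomerance, and we show
that every pair of multiplicities occurs often.

\begin{thm}\label{thm1}
For all integers $l\ge2$ and $k\ge1$ there are infinitely many $n$ with
$A(n)=l$ and $B(n)=k$. Moreover, there is an absolute constant $C$ such that
\[
\#\{n\le x: A(n)=l,\ B(n)=k\}\ge\frac{x}{(\log x)^C}
\qquad(x\ge x_0(l,k)).
\]
\end{thm}

As far as we know, no pair $l,k$ had been shown to occur infinitely often.
Only the value of $C$ can be improved, since Erd\H os \cite{E35} proved that
\begin{equation}\label{totients}
\#\{n\le x:A(n)\ge1\}\ll_\eps \frac{x}{(\log x)^{1-\eps}}\qquad(\eps>0).
\end{equation}

Theorem \ref{thm1} is a consequence of a more precise statement: any fiber of
$\phi$ and any fiber of $\sigma$ can be dilated so as to become the two fibers
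over a single integer. For a set $S$ of integers, write $tS=\{ty:y\in S\}$.

\begin{thm}\label{thm2}
There are absolute constants $C$ and $J$ with the following property. Let $m$
be a value of $\phi$ and let $m'$ be a value of $\sigma$. For all large $x$,
there are at least $x/(\log x)^C$ integers $n\le x$ such that
\[
\phi^{-1}(n)=t\,\phi^{-1}(m),\qquad \sigma^{-1}(n)=t'\sigma^{-1}(m')
\]
for some positive integers $t,t'$ depending on $n$. If $m=m'$, we may also
require each of $t,t'$ to be a product of exactly $J$ distinct primes.
\end{thm}

To deduce Theorem \ref{thm1}, take $m$ with $A(m)=l$ from
\cite[Theorem 1]{F99} and $m'$ with $B(m')=k$ from \cite[Theorem 1]{FK}.
The case $m=m'=1$ shows, incidentally, that $\phi(a)=\sigma(b)$ has infinitely
many squarefree solutions, as asked in \cite[\S5]{FLP}.

The deepest result used for Theorem \ref{thm2} is Maynard's extension \cite{M}
of the Bombieri--Vinogradov theorem, which builds on work of Bombieri, Fouvry,
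Friedlander, Iwaniec and Zhang. We do not need the recent work on the prime
factors of $p-1$ and on large fibers of $\phi$ \cite{O1,O2}, or the zero-free
half-plane of \cite{O3}.

Our starting point is an identity. Suppose that, with indices taken modulo $J$,
the numbers
\begin{equation}\label{cycle}
p_i=a_iu_iv_i+1,\qquad q_i=b_iv_iu_{i+1}-1\qquad(1\le i\le J)
\end{equation}
are prime, and that $m\prod a_i=m'\prod b_i$. Then
\[
m\prod_{i=1}^J(p_i-1)=m'\prod_{i=1}^J(q_i+1).
\]
We view \eqref{cycle} as a cycle in a graph whose vertices are integers of size
$X$ without small prime factors. To show that a vertex $u$ has many neighbors,
we must count primes of size $X^2$ in progressions with moduli a little larger
than $X$. This is done in Section \ref{sec:progressions}, where we find that the
paths of length two form a dense directed graph. In Section \ref{sec:cycles} we
show that density alone forces many cycles of bounded length, and that the ratio
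$\prod a_i/b_i$ can be prescribed within a subgroup $H$ of finite index in the
multiplicative group $\Qp$ of positive rationals. The resulting integers have a
bounded number of divisors, so an upper bound sieve rules out unwanted preimages
(Section \ref{sec:clean}). In Section \ref{sec:proof} we move $m$ into the coset
$m'H$, changing its fiber only by a dilation, and we prove Theorem \ref{thm2}.
Section \ref{sec:further} contains some questions.

Solutions in which each $p_i-1$ shares its factors among several $q_j+1$ occur
in the conditional work \cite{FP1}. A subgroup of finite index also appears in
the study of the group generated by shifted primes; see Elliott \cite{El}.
The idea of enlarging a totient without changing its multiplicity is due to
Erd\H os \cite{E58}, and our version of it uses a method of Ford \cite{F99}.

\section{Primes in progressions and a dense graph}\label{sec:progressions}

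The letters $p,q,r,P$ denote primes, and $s$ denotes a sign $\pm1$. We write
$\omega(n)$ and $\Omega(n)$ for the number of prime factors of $n$, counted
without and with multiplicity, and $\pi(y;n,s)$ for the number of primes
$p\le y$ with $p\equiv s\pmod n$. A totient is a value of $\phi$.

We use two standard sieve results. First, if $\rho(r)\le3$ residue classes are
removed from an interval of length $Y\ge2$ for each prime $r\le Y$, then the
number of integers remaining is
\begin{equation}\label{sieve}
\ll Y\exp\Big(-\sum_{r\le Y}\frac{\rho(r)}{r}\Big),
\end{equation}
with an absolute constant \cite[Theorem 2.2]{HR}. The second is the fundamental
lemma \cite[Lemma 6.3]{IK}. We also need the following theorem of Maynard.

\begin{lem}[{\cite[Corollary 1.2]{M}}]\label{Maynard}
Fix $0<\Delta<1/42$, $0<\eta<(1-42\Delta)/4$ and $D>0$. Let $\mathcal Q$ be the
set of $n\le y^{1/2+\Delta}$ having a divisor $d$ with
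\[
y^{2\Delta+\eta}<d<\min\big(y^{1/10-7\Delta/5-\eta},\,y^{1/2-19\Delta-\eta}\big).
\]
Then, for $s=\pm1$,
\[
\sum_{n\in\mathcal Q}\Big|\pi(y;n,s)-\frac{\pi(y)}{\phi(n)}\Big|
\ll_{\Delta,\eta,D}\frac{y}{(\log y)^D}.
\]
\end{lem}

Let $0<\del\le1/100$, let $X$ be large, and put
\[
z=X^{\del^2},\qquad I=(X^{3\del},X^{1/10}].
\]
Let $\UU$ be the set of integers in $(X,2X]$ with no prime factor $\le z$, and
let $\VV=\VV(X)$ be the set of members of $\UU$ having a prime factor in $I$.
For a positive even integer $a$ and $u\in\VV$, define
\[
\deg_{a,s}(u)=\#\{v\in\VV:auv+s\text{ is prime}\},\qquad
\kappa_a=\frac{a}{\phi(a)\log X}.
\]
In the rest of this section, implied constants are absolute unless subscripts
indicate otherwise. It is important that they do not depend on $a$ or $b$.
The meaning of ``$X$ is large'' and the terms $o(\cdot)$ may depend on all fixed
parameters.

\begin{lem}\label{degree}
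If $\del$ is a sufficiently small absolute constant, then
$\#\VV\asymp X/\log z$, and for each fixed even $a$, each $s$ and all large $X$,
\begin{enumerate}
\item[(i)] $\deg_{a,s}(u)\ll\kappa_a\#\VV$ for every $u\in\VV$;
\item[(ii)] $\deg_{a,s}(u)\gg\kappa_a\#\VV$ for all but $o(\#\VV)$ of the
$u\in\VV$.
\end{enumerate}
\end{lem}

\begin{proof}
The unsubscripted constants in this proof do not depend on $\del$. By the
fundamental lemma, $\#\UU\asymp X/\log z$. Since
$\sum_{r\in I}1/r=\log(1/\del)+O(1)$, \eqref{sieve} gives
$\#(\UU\setminus\VV)\ll\del X/\log z$. This proves the first assertion.

Fix $u\in\VV$. Its prime factors have reciprocal sum $o(1)$. Sieve
$v\in(X,2X]$ by removing the class $0$ for $r\le z$, and the root of $auv+s$ for
$r\le X$ with $r\nmid au$. By \eqref{sieve}, there are $O(\kappa_aX/\log z)$
values $v\in\UU$ with $auv+s$ prime, which gives (i). Removing also the class $0$
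for $r\in I$, we get
\begin{equation}\label{outside}
\#\{v\in\UU\setminus\VV:auv+s\text{ is prime}\}\ll\del\,\kappa_a\frac{X}{\log z}.
\end{equation}

For (ii), let $\NN$ be the set of $n\le2aX^{1+\del}$ with a prime factor in $I$,
and put
\[
E(n)=\max_{X^2\le y\le5aX^2}\Big|\pi(y;n,s)-\frac{\pi(y)}{\phi(n)}\Big|.
\]
For every $y$ in this range, $\NN$ is contained in the set $\mathcal Q$ of Lemma
\ref{Maynard} with $\Delta=3\del/5$ and $\eta=\del/10$. Apply that lemma, with
$D=22$, at points $y$ spaced $X^2/(\log X)^{12}$ apart. Between consecutive
points, the expression inside the absolute value changes by
$O(1+X^2/(\phi(n)\log^{12}X))$. Hence
\begin{equation}\label{level}
\sum_{n\in\NN}E(n)\ll_{a,\del}\frac{X^2}{(\log X)^{10}}.
\end{equation}

Let $Y_u$ be the number of primes in $(auX+s,2auX+s]$, so that
$Y_u\gg auX/\log X$. Let $d$ be squarefree with all prime factors $\le z$. The
number of $v\in(X,2X]$ with $d\mid v$ and $auv+s$ prime is
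\[
\frac{Y_u}{\phi(aud)}+O(E(aud))=\frac{Y_u}{\phi(a)\phi(u)}\,g(d)+O(E(aud)).
\]
Here $g$ is multiplicative, with $g(r)=1/r$ for $r\mid a$ and $g(r)=1/(r-1)$
otherwise. As $a$ is even, this is a sieve problem of dimension one, uniformly
in $a$, and $\prod_{r\le z}(1-g(r))\gg1/\log z$. The fundamental lemma with level
$X^\del=z^{1/\del}$ gives, for small $\del$ and an absolute $c_0>0$,
\[
\#\{v\in\UU:auv+s\text{ is prime}\}\ge c_0\kappa_a\frac{X}{\log z}
-O\Big(\sum_{d}E(aud)\Big),
\]
the sum being over the $d\le X^\del$ described above. Each $aud$ lies in $\NN$.
It determines $u$ and $d$, since $u$ is its largest divisor free of primes
$\le z$. By \eqref{level}, the last sum is therefore at most $X/(\log X)^5$ for
all but $O_{a,\del}(X/(\log X)^5)$ values of $u$. Subtracting \eqref{outside}
proves (ii) when $\del$ is small enough.
\end{proof}

We now fix $\del$, so that $\#\VV\asymp X/\log X$. For positive even $a,b$ and
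$u,w\in\VV$, let
\[
T_{a,b}(u,w)=\#\{v\in\VV: auv+1\text{ and }bvw-1\text{ are prime}\}.
\]

\begin{lem}\label{dense}
There are absolute constants $c_1>0$ and $0<\theta<1$ such that the following
holds for each fixed pair of even $a,b$. For all but $o(\#\VV)$ of the
$u\in\VV$, there are at least $\theta\#\VV$ values $w\in\VV$ with
\begin{equation}\label{arc}
T_{a,b}(u,w)\ge \frac{c_1\#\VV}{\log^2X}.
\end{equation}
\end{lem}

\begin{proof}
Write $T=T_{a,b}$ and $\mu=\kappa_a\kappa_b\#\VV$. Let $\mathcal B$ be the
exceptional set in Lemma \ref{degree}(ii) for $\deg_{b,-1}$. By Lemma
\ref{degree}(i), there are $o(\kappa_a(\#\VV)^2)$ pairs
$(u,v)\in\VV\times\mathcal B$ with $auv+1$ prime. Thus, for all but $o(\#\VV)$
values of $u$, there are $\gg\kappa_a\#\VV$ values $v\in\VV\setminus\mathcal B$
with $auv+1$ prime. For these $u$,
\begin{equation}\label{first}
\sum_{w\in\VV}T(u,w)\gg\mu\,\#\VV .
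\end{equation}

Next, let $u,w\in\VV$ be arbitrary. If $r\nmid abuw$, the roots $v$ of $auv+1$
and $bvw-1$ modulo $r$ are nonzero, and they are distinct unless
$r\mid au+bw$. By \eqref{sieve},
\[
T(u,w)^2\ll\mu^2\prod_{\substack{r\mid au+bw\\ r\nmid ab}}\Big(1+\frac2r\Big)
\le\mu^2\sum_{\substack{d\mid au+bw\\(d,ab)=1}}\frac{2^{\omega(d)}}{d}.
\]
Given $u$ and $d$, the number $w$ lies in one residue class modulo $d$. If
$d\le\sqrt X$, this class contains $O(\#\VV/\phi(d))$ members of $\UU$, again by
\eqref{sieve}. If $\sqrt X<d\le2(a+b)X$, it contains $O(\sqrt X)$ members. So,
for large $X$,
\begin{equation}\label{second}
\sum_{w\in\VV}T(u,w)^2\ll\mu^2\Big(\#\VV\sum_{d\ge1}\frac{2^{\omega(d)}}{d\phi(d)}
+\sqrt X\log^2X\Big)\ll\mu^2\#\VV .
\end{equation}
If $c_1$ is small, the $w$ with $T(u,w)\ge c_1\mu$ contribute at least half of
the sum in \eqref{first}. By \eqref{second} and Cauchy's inequality, there are
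$\gg\#\VV$ such $w$. Finally, $\mu\ge\#\VV/\log^2X$.
\end{proof}

\section{Cycles with a prescribed product}\label{sec:cycles}

This section is purely combinatorial. A directed graph on a set $V$ is a subset
of $V\times V$, and $[N]=\{1,\dots,N\}$.

\begin{lem}\label{cycles}
For each $0<\theta<1$ there is an integer $J\ge2$ with the following property.
Let $G$ be a countable abelian group, written multiplicatively. For $\nu\ge1$
and $g\in G$, let $\DD_{\nu,g}$ be a directed graph on a nonempty finite set
$V_\nu$. Suppose that, for each $g$, the proportion of vertices with out-degree
less than $\theta\#V_\nu$ in $\DD_{\nu,g}$ tends to $0$ as $\nu\to\infty$. Then
$G$ has a subgroup $H$ of finite index such that each $h\in H$ can be written as
$h=g_1\cdots g_J$ with
\begin{equation}\label{many}
\limsup_{\nu\to\infty}\frac{\#\{(u_1,\dots,u_J)\in V_\nu^J:
(u_i,u_{i+1})\in\DD_{\nu,g_i}\text{ for all }i\}}{(\#V_\nu)^J}>0 .
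\end{equation}
Here $u_{J+1}=u_1$.
\end{lem}

\begin{proof}
We suppress the index $\nu$. Choose $N\ge2$ with
$(N+1)(1-\theta)^{N-1}\le\theta/5$. Say that $y\in V$ is \emph{$g$-linked} to
$y'\in V$ if there are at least $\theta\#V/(2N)$ vertices $w$ with
$(y,w)\in\DD_g$ and $(w,y')\in\DD_1$.

\medskip
\emph{Step 1: reduction to $N$ states.}
Choose $\mathbf y=(y_1,\dots,y_N)\in V^N$ uniformly at random. Let
$Z(\mathbf y)$ be the set of $w$ such that $(w,y_j)\in\DD_1$ for at most one
index $j$. The expected size of $Z(\mathbf y)$ is at most $(\theta/5+o(1))\#V$.
Hence $\#Z(\mathbf y)\le\theta\#V/2$ with probability at least $3/5-o(1)$.

Let $\Sigma\subset G$ be finite. With probability $1-o(1)$, each $y_i$ has
out-degree at least $\theta\#V$ in $\DD_g$ for every $g\in\Sigma$. When both
events occur, each $y_i$ has at least $\theta\#V/2$ out-neighbors in $\DD_g$
outside $Z(\mathbf y)$, and each of these has an arc of $\DD_1$ to some $y_j$
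with $j\ne i$. So $y_i$ is $g$-linked to some $y_j$ with $j\ne i$.

Consider families $(f_g)_{g\in\Sigma}$ of maps $f_g:[N]\to[N]$ without fixed
points. Call such a family \emph{popular} if the set
\[
\YY=\{\mathbf y\in V^N: y_i\text{ is $g$-linked to }y_{f_g(i)}
\text{ for all }i\in[N],\ g\in\Sigma\}
\]
satisfies $\limsup\#\YY/(\#V)^N>0$. There are finitely many families for each
$\Sigma$, so the preceding paragraph shows that one of them is popular. A
restriction of a popular family is popular. By K\"onig's lemma, there is a
family $(f_g)_{g\in G}$ all of whose finite restrictions are popular. Fix it.

\medskip
\emph{Step 2: lifting closed walks.}
Suppose that $i_{t+1}=f_{g_t}(i_t)$ for $1\le t\le K$, with $i_{K+1}=i_1$. We
claim that the word
\[
g_1,\ 1,\ g_2,\ 1,\ \dots,\ g_K,\ 1
\]
satisfies \eqref{many}, with $2K$ in place of $J$. Take the set $\YY$ belonging
to $\Sigma=\{g_1,\dots,g_K\}$, and let $\beta=\#\YY/(\#V)^N$. Choose independent
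uniform vertices $y_i^{(t)}$ for $i\in[N]$ and $t\in[K]$. The probability that
\[
\big(y_1^{(t_1)},\dots,y_N^{(t_N)}\big)\in\YY
\quad\text{for all }(t_1,\dots,t_N)\in[K]^N
\]
is at least $\beta^{K^N}$. This is the standard count of boxes in a dense
hypergraph: apply the inequality $\mathbb E(F^K)\ge(\mathbb EF)^K$, for $F\ge0$,
once for each of the $N$ coordinates.

Put $x_t=y_{i_t}^{(t)}$ and $x_{K+1}=x_1$, so that $(x_1,\dots,x_K)$ is uniform
on $V^K$. Since $i_t\ne i_{t+1}$, on the above event $x_t$ and $x_{t+1}$ are the
entries in positions $i_t$ and $i_{t+1}$ of a member of $\YY$. Thus $x_t$ is
$g_t$-linked to $x_{t+1}$ for every $t$. Inserting the intermediate vertices, we
obtain at least $\beta^{K^N}(\theta/2N)^K(\#V)^{2K}$ of the required tuples.
This proves the claim.

\medskip
\emph{Step 3: the subgroup.}
Let $\PP\subset[N]$ be the set of periodic points of $f_1$, and put
\[
F_g=f_1^{\,N!-1}\circ f_g .
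\]
Each $F_g$ maps $\PP$ into $\PP$, and $F_1$ is the identity on $\PP$. Let
$\PP_0$ be a minimal nonempty subset of $\PP$ that is mapped into itself by every
$F_g$. We consider walks in $\PP_0$ with steps $i\mapsto F_g(i)$. The
\emph{value} of a walk is the product of the elements $g$ used. By minimality,
any state of $\PP_0$ can be reached from any other in fewer than $N$ steps.

Fix $i_0\in\PP_0$, and let $W_n$ be the set of values of closed walks of length
$n$ from $i_0$. Since $F_1$ is the identity,
\[
1\in W_n\subset W_{n+1},\qquad W_nW_{n'}\subset W_{n+n'} .
\]
A step $F_g$ consists of $N!$ steps of the original maps, with labels
$g,1,\dots,1$. By Step 2, it therefore suffices to show that $W_{6N^4}$ contains
a subgroup of finite index. We may then take $J=12N^4N!$.

For $i\in\PP_0$, let $\tau_i$ be the value of a walk from $i$ to $i_0$ of length
less than $N$. For any $g\in G$ we have $g\tau_i\in W_N$ with $i=F_g(i_0)$.
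Hence
\begin{equation}\label{cover}
G\text{ is covered by at most $N$ translates of }W_N .
\end{equation}

Next we find inverses. Let $h_0\in W_{N^2}$ be the value of a closed walk from
$i_0$, of length at most $N^2$, that visits every state of $\PP_0$. For any $g$,
the map $F_g$ has a cycle in $\PP_0$ of some length $n$ with $1\le n\le N$.
Inserting this cycle into the walk gives $h_0g^n\in W_{N^2+N}$. Given
$w\in W_N$, take $g=(h_0w)^{-1}$. Then
\[
w^{-1}=(h_0g^n)(h_0w)^{n-1}\in W_{N(N^2+N)}\subset W_{2N^3}.
\]
So the set $S=W_N\cup W_N^{-1}$ is contained in $W_{2N^3}$.

Let $H$ be the group generated by $S$. By \eqref{cover}, its index is at most
$N$. Suppose that a shortest expression for some $h\in H$ as a product of
members of $S$ has at least $3N$ factors. Among the partial products of lengths
$0,3,\dots,3N$, two lie in the same translate of $W_N$. Their quotient is a
product of at least three consecutive factors. It also lies in $W_NW_N^{-1}$, so
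it is a product of two members of $S$. This contradicts minimality. Therefore
$H\subset W_{3N\cdot2N^3}=W_{6N^4}$.
\end{proof}

\section{Excluding unwanted preimages}\label{sec:clean}

Fix a positive integer $M$ and a simple graph on $[K]$ with $E$ edges. To each
edge $e$ attach a positive integer $a_e$ and a sign $s_e$. Implied constants in
this section may depend on all these data, and $X$ is large in terms of them.

Call $(u_1,\dots,u_K)\in\UU^K$ a \emph{prime configuration} if
\[
P_e=a_eu_iu_j+s_e
\]
is prime for every edge $e=\{i,j\}$. Put $R=u_1\cdots u_K$. Then $(M,R)=1$ and
$\Omega(R)=O(1)$. We call a prime configuration \emph{clean} if $R$ is
squarefree and the following hold for every prime power $P^j$ with $j\ge1$.
\begin{enumerate}
\item[(a)] If $\phi(P^j)$ divides $MR$ but not $M$, then $j=1$ and $P=P_e$ for
an edge with $s_e=1$.
\item[(b)] If $\sigma(P^j)$ divides $MR$ but not $M$, then $j=1$ and $P=P_e$ for
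an edge with $s_e=-1$.
\end{enumerate}

\begin{lem}\label{clean}
The number of prime configurations that are not clean is
\[
O\big(X^K/(\log X)^{K+E+1}\big).
\]
\end{lem}

\begin{proof}
For any $d$, the number of tuples in $\UU^K$ with $d\mid R$ is $O(X^K/d)$.
Indeed, if there is such a tuple, then $d$ has only $O(1)$ factorizations
$d=d_1\cdots d_K$, and each allows at most $\prod(2X/d_i)$ tuples with
$d_i\mid u_i$. Summing over $d=r^2$ with $r>z$ shows that $R$ is squarefree apart
from $O(X^K/z)$ tuples.

A divisor of $MR$ that does not divide $M$ has the form $cd$, where $c\mid M$,
$d\mid R$ and $d>z$. There are $O(\sqrt y)$ numbers $\sigma(P^j)\le y$ with
$j\ge2$, so those exceeding $z$ have reciprocal sum $O(z^{-1/2})$. Thus (b) fails
with $j\ge2$ for only $O(X^Kz^{-1/2})$ tuples.

Also, (a) for $j=1$ implies (a) for $j\ge2$. For suppose that $j\ge2$ and
$\phi(P^j)\mid MR$. If $P\le z$, then $\phi(P^j)$ is coprime to $R$ and divides
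$M$. If $P>z$, then $P\mid R$ and so $P\le2X$. But $P-1$ divides $MR$ and exceeds
$M$, so $P=P_e>X^2$ for some edge, a contradiction.

It remains to count the configurations for which some number
\begin{equation}\label{extra}
c\,d_1\cdots d_K+s\qquad(c\mid M,\quad d_i\mid u_i,\quad d_1\cdots d_K>1)
\end{equation}
is a prime different from all the $P_e$ with $s_e=s$. Fix $c$ and $s$. For each
$i$, fix which of the cases $d_i=1$, $d_i=u_i$, $1<d_i<u_i$ occurs. Suppose the
third case occurs for $h$ indices. For each of these, write $u_i=d_id_i'$ and
replace the variable $u_i$ by the two variables $d_i,d_i'$, both of which exceed
$z$. There are now $n=K+h$ variables. Splitting the $h$ variables $d_i$ into
dyadic ranges, we cover all possibilities by $O((\log X)^h)$ boxes, each having
volume $O(X^K)$ and all sides $\gg z$.

Consider the following $t=n+E+1$ polynomials: the $n$ variables, the $E$
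polynomials $P_e$, and \eqref{extra}. The last $E+1$ have the form
$c'\mathbf m\pm1$, where $c'>0$ and $\mathbf m$ is a nonconstant squarefree
monomial. They are distinct: the graph is simple, and we may discard the case
in which \eqref{extra} is identically some $P_e$, for then $s=s_e$.

Modulo a sufficiently large prime $r$, each of the $t$ polynomials has
$r^{n-1}+O(r^{n-2})$ zeros, and any two have $O(r^{n-2})$ common zeros. The latter
is clear if one of the two is a variable. Two distinct polynomials
$c'\mathbf m\pm1$ with the same monomial have no common zero. If the monomials
differ, some variable occurs in only one of them. The other polynomial has at
most $r^{n-2}$ zeros in the remaining variables, and each extends to at most one
common zero. Hence the product of the $t$ polynomials vanishes on a proportion
$t/r+O(1/r^2)$ of $(\mathbb Z/r\mathbb Z)^n$.

At the points being counted, this product has no prime factor $\le z^{1/10}$.
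The integer points of each box are equidistributed modulo any $d\le z^{1/10}$,
with relative error $O(d/z)$. An upper bound sieve of dimension $t$ and level
$z^{1/10}$ therefore leaves $O(X^K/(\log X)^t)$ points in each box. The total is
\[
\ll(\log X)^h\,\frac{X^K}{(\log X)^{K+h+E+1}},
\]
as required.
\end{proof}

\begin{lem}\label{fiber}
Let $X$ be large and consider a clean configuration. If the edges with $s_e=1$
form a perfect matching of $[K]$, and $M=m\prod_{s_e=1}a_e$ with $m$ an integer,
then their primes $P_e$ are distinct and
\[
\phi^{-1}(MR)=\Big(\prod_{s_e=1}P_e\Big)\phi^{-1}(m).
\]
The same holds with $\sigma$ in place of $\phi$ and $s_e=-1$ in place of $s_e=1$.
\end{lem}

\begin{proof}
As $R$ is squarefree, the numbers $(P_e-1,R)=u_iu_j$, for $e=\{i,j\}$ in the
matching, are pairwise coprime. They exceed 1 and their product is $R$. In
particular the $P_e$ are distinct.

Let $\phi(y)=MR$. By (a), each prime power exactly dividing $y$ either is one of
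these $P_e$ or has totient coprime to $R$. Since $R\mid\phi(y)$, all the $P_e$
must occur. So $y=y_0\prod P_e$, where $y_0$ is coprime to the $P_e$, and
$\phi(y_0)=m$. Conversely, if $\phi(y_0)=m$, then the prime factors of $y_0$ are
at most $m+1$, and so $\phi(y_0\prod P_e)=MR$. The proof for $\sigma$ is the
same, using (b).
\end{proof}

\section{Moving a fiber and the proof of Theorem \ref{thm2}}\label{sec:proof}

Say that a prime power $p^j$ \emph{preserves the fiber of $m$} if
\[
\phi^{-1}\big(m\phi(p^j)\big)=p^j\phi^{-1}(m).
\]
``Almost all primes'' will mean all primes outside a set of relative density
zero. The case $j=1$ of the next lemma goes back to Erd\H os \cite{E58}. For
$j=2$ we follow Ford \cite[Lemma 3.2]{F99} in combining \eqref{totients} with
Page's theorem.

\begin{lem}\label{generic}
Fix $m\ge1$. For almost all primes $p$, both $p$ and $p^2$ preserve the fiber of
$m$.
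\end{lem}

\begin{proof}
Implied constants may depend on $m$. Let $x$ be large, and put
\[
L=\log x,\qquad y_1=\exp(L^{0.95}),\qquad y_2=\exp(L^{0.96}),\qquad
y_3=\exp(L^{0.97}).
\]
We first show that all but $o(x/L)$ primes $p\in(x,2x]$ have these properties.
\begin{enumerate}
\item[(I)] $\Omega(p-1)\le1.1\log L$.
\item[(II)] Whenever $p-1=bP$ with $P>y_1$ prime, we have $P-1\nmid mb$.
Moreover, for each $d\mid mb$, the number $dp+1$ is composite, and $dP+1$ is
composite unless $d=b$.
\item[(III)] There is no totient $c\le y_2$ dividing $m(p-1)$ for which
$mp(p-1)/c+1$ is prime.
\end{enumerate}

Property (I) holds for almost all $p$, because $\Omega(p-1)$ has normal order
$\log\log p$ \cite{E35}.

For (II), the number of pairs $b,P$ with $bP\le2x$, $P>y_1$ and $P-1\mid mb$ is
$\ll\sum_{P>y_1}x/P^2\ll x/y_1$. Now fix $b\le2x/y_1$ and $d\mid mb$. In each of
the triples
\[
P,\quad bP+1,\quad d(bP+1)+1\qquad\text{and}\qquad
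P,\quad bP+1,\quad dP+1\quad(d\ne b),
\]
the three linear forms in $P$ are pairwise nonproportional, with coefficients
$x^{O(1)}$. By the upper bound sieve, they are simultaneously prime for
\[
\ll\frac{x(\log L)^3}{b(\log y_1)^3}
\]
values $P\le2x/b$. If $p$ satisfies (I), there are $O(2^{1.1\log L})$ choices of
$d$ for each $b$, and $1.1\log2<0.77$. Summing over $b$, we find that
$O(xL^{1+0.77-2.85})=o(x/L)$ primes satisfy (I) but not (II).

For (III), fix a totient $c\le y_2$, and put $m_1=m/(m,c)$ and $c_1=c/(m,c)$.
If $c\mid m(p-1)$, then $p=c_1t+1$ for an integer $t$, and
\[
mp(p-1)/c+1=F(t):=m_1t(c_1t+1)+1 .
\]
The discriminant of $F$ is $D=m_1(m_1-4c_1)$. If $D$ is a square, then $F$ is a
product of two integer linear polynomials with constant terms $\pm1$, and $F(t)$
is composite since $t$ is large. Otherwise write $D=D_0f^2$, where $D_0\ne1$ is
a fundamental discriminant, and note that $|D|\le Q:=4m^2y_2$. For $r>y_3$, the
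polynomial $F$ has $1+(\frac{D_0}{r})$ roots modulo $r$, none of which is a root
of $c_1t+1$. By \eqref{sieve}, the number of $p$ for which $F(t)$ is prime is
\begin{equation}\label{quadratic}
\ll\frac{x}{\phi(c_1)L}\exp\Big(-\sum_{y_3<r\le\sqrt x}
\frac{1+(\frac{D_0}{r})}{r}\Big).
\end{equation}

By Page's theorem \cite[Ch.~14]{Da}, for a suitable absolute $c_2>0$ there is at
most one fundamental discriminant $D^*$ with $|D^*|\le Q$ whose $L$-function has
a real zero $\beta>1-c_2/\log Q$. The classical bound
$1-\beta\gg|D^*|^{-1/2}(\log|D^*|)^{-2}$ gives $|D^*|\gg L$.

If $D_0\ne D^*$, the prime number theorem for characters
\cite[Theorem 5.27]{IK} gives
$\sum_{n\le y}\Lambda(n)(\frac{D_0}{n})\ll y/L$ for $y_3\le y\le x$, since
$\log y/\log Q\gg L^{0.01}$. By partial summation, the exponential in
\eqref{quadratic} is then $O(L^{-0.03})$. By \eqref{totients}, the sum of
$1/\phi(c_1)$ over all totients $c\le y_2$ is $O(L^{0.01})$. So these $c$
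contribute $O(xL^{-1.02})$.

If $D_0=D^*$, then $c$ is determined by $m_1$ and $f$, and $c_1\gg|D^*|f^2$.
Bounding the exponential by 1, we see that these $c$ contribute
$O(xL^{-2}\log L)$. This proves the assertion about (III).

Now let $p>m+1$ satisfy (I)--(III). Clearly
$p^j\phi^{-1}(m)\subset\phi^{-1}(m\phi(p^j))$, and we prove the reverse
inclusions.

Suppose $\phi(y)=m(p-1)$. By (I), we can write $p-1=bP$ with $P>y_1$. Since
$P-1\nmid mb$, we have $P^2\nmid y$. So $y$ has a prime factor $dP+1$ with
$d\mid mb$, and by (II) this prime is $p$. As $p\nmid\phi(y)$, we have
$p\,\|\,y$ and $\phi(y/p)=m$.

Suppose $\phi(y)=mp(p-1)$. If $p^2\mid y$, then $p^2\,\|\,y$ and
$\phi(y/p^2)=m$, as required. Otherwise $y$ has a prime factor $P'=dp+1$ with
$d\mid m(p-1)$. Since $P'\nmid\phi(y)$, we have $P'\,\|\,y$, and so
\[
c=m(p-1)/d=\phi(y/P')
\]
is a totient. If $c$ has a prime factor $P>y_1$, then $p-1=bP$ and $d\mid mb$,
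contrary to (II). If not, then $c\le my_1^{1.1\log L}\le y_2$ by (I), contrary
to (III).
\end{proof}

We need both exponents because $\phi(p^2)/\phi(p)=p$. A character that is
trivial on both kinds of multiplier must be trivial on almost all primes.

\begin{lem}\label{move}
Let $H$ be a subgroup of finite index in $\Qp$, and let $m$ be a totient. Every
coset of $H$ contains an integer $\tilde m$ such that
$\phi^{-1}(\tilde m)=t\,\phi^{-1}(m)$ for some positive integer $t$.
\end{lem}

\begin{proof}
Call a coset of $H$ \emph{available} if, for every integer $m_0\ge1$, it contains
$\phi(p^j)$ for some prime power $p^j$ that preserves the fiber of $m_0$. We may
multiply $m$ successively by members of any sequence of available cosets,
changing its fiber only by dilations. Since $\Qp/H$ is finite, it suffices to
prove that the available cosets generate this group. So let $\chi$ be a
character of $\Qp/H$ that equals 1 on every available coset. We must show that
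$\chi$ is trivial.

Let $j\in\{1,2\}$. By Lemma \ref{generic}, if a coset is not available, then the
primes $p$ with $\phi(p^j)$ in that coset have relative density zero. Hence
$\chi(p-1)=\chi(p(p-1))=1$ for almost all $p$. It follows that the set
$\mathcal E$ of primes $r$ with $\chi(r)\ne1$ has relative density zero.

By \eqref{sieve} and partial summation, the number of $u\in\UU$ with a prime
factor in $\mathcal E$ is
\[
\ll\#\{r\in\mathcal E:r\le2X\}
+\frac{X}{\log z}\sum_{\substack{z<r\le2X/z\\ r\in\mathcal E}}\frac1r=o(\#\VV).
\]
Fix an even $a$. By the two parts of Lemma \ref{degree}, for all large $X$ there
are $\gg X^2/(\log X)^3$ pairs $(u,v)\in\VV^2$ for which $p=auv+1$ is prime and
$\chi(u)=\chi(v)=1$. For these pairs, $\chi(p-1)=\chi(a)$. There are finitely
many cosets. So there is one coset $\gamma$, with $\chi(\gamma)=\chi(a)$, that
contains $p-1$ for $\gg_H X^2/(\log X)^3$ such pairs, for an unbounded set of $X$.

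Given $m_0$, apply Lemma \ref{clean} to the graph consisting of one edge, with
$a_e=a$, $s_e=1$ and $M=m_0a$. Only $O_{a,m_0}(X^2/(\log X)^4)$ of the pairs are
not clean. Thus, for suitably large $X$, some clean pair has $p-1\in\gamma$. By
Lemma \ref{fiber}, this $p$ preserves the fiber of $m_0$. Hence $\gamma$ is
available, and $\chi(a)=1$. The even integers generate $\Qp$, so $\chi$ is
trivial.
\end{proof}

\bigskip

We can now prove Theorem \ref{thm2}. Let $\theta$ be the constant of Lemma
\ref{dense}, let $J$ be the corresponding integer from Lemma \ref{cycles}, and
put $C=4J+2$. These constants are absolute. Suppose that, for some $m$ and $m'$,
the asserted lower bound fails along a sequence $x_\nu\to\infty$. Put
\[
X_\nu=\Big(\frac{x_\nu}{\log x_\nu}\Big)^{1/(2J)},\qquad V_\nu=\VV(X_\nu).
\]
For each $g\in\Qp$, fix positive even integers $a(g),b(g)$ with $g=a(g)/b(g)$.
Let $\DD_{\nu,g}$ be the set of $(u,w)\in V_\nu^2$ satisfying \eqref{arc} with
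$X=X_\nu$, $a=a(g)$ and $b=b(g)$. By Lemma \ref{dense}, these graphs satisfy the
hypothesis of Lemma \ref{cycles}. Let $H$ be the resulting subgroup of $\Qp$.

By Lemma \ref{move}, there is an integer $\tilde m\in m'H$ whose fiber under
$\phi$ is a dilate of that of $m$. If $m=m'$, we simply take $\tilde m=m$. Write
\[
m'/\tilde m=g_1\cdots g_J
\]
as in Lemma \ref{cycles}, and put
\[
a_i=a(g_i),\qquad b_i=b(g_i),\qquad
M=\tilde m\,a_1\cdots a_J=m'\,b_1\cdots b_J .
\]
None of these numbers depends on $\nu$, and implied constants may now depend on
them and on the sequence $(x_\nu)$.

By \eqref{many}, for infinitely many $\nu$ there are $\gg(\#V_\nu)^J$ tuples
$(u_1,\dots,u_J)$ with $(u_i,u_{i+1})\in\DD_{\nu,g_i}$ for all $i$. Take such a
$\nu$ large, and write $x=x_\nu$ and $X=X_\nu$. For each tuple and each $i$,
\eqref{arc} supplies $\gg X/(\log X)^3$ values $v_i\in V_\nu$ for which both
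numbers $p_i,q_i$ in \eqref{cycle} are prime. We thus have
\[
\gg\frac{X^{2J}}{(\log X)^{4J}}
\]
prime configurations $(u_1,v_1,\dots,u_J,v_J)$ on a cycle with $2J$ vertices and
$2J$ edges. By Lemma \ref{clean}, all but $O(X^{2J}/(\log X)^{4J+1})$ of them are
clean.

For a clean configuration, let $n=M\prod_i u_iv_i$. The edges of each sign form
a perfect matching, so Lemma \ref{fiber} gives
\[
\phi^{-1}(n)=p_1\cdots p_J\,\phi^{-1}(\tilde m),\qquad
\sigma^{-1}(n)=q_1\cdots q_J\,\sigma^{-1}(m'),
\]
with the $p_i$ distinct and the $q_i$ distinct. So $n$ has all the properties
required in Theorem \ref{thm2}, and $n\le M(2X)^{2J}\le x$. Since $n/M$ has
$O(1)$ prime factors, each $n$ comes from $O(1)$ configurations. The number of
integers $n$ obtained is therefore
\[
\gg\frac{X^{2J}}{(\log X)^{4J}}\gg\frac{x}{(\log x)^{4J+1}} .
\]
This exceeds $x/(\log x)^C$ for large $\nu$, contrary to the choice of $x_\nu$.
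Theorem \ref{thm2} follows, and with it Theorem \ref{thm1}.

\section{Further problems}\label{sec:further}

\begin{enumerate}
\item
Our value of $C$ is enormous. Is the number of $n\le x$ with $A(n)=l$ and
$B(n)=k$ equal to $x/(\log x)^{1+o(1)}$ for every $l\ge2$ and $k\ge1$?

\item
Each multiplicity $l\ge2$ is attained by a positive proportion of all totients
\cite[Corollary 3]{F99}. Is each pair $l,k$ attained by a positive proportion of
the common values of $\phi$ and $\sigma$?

\item
As written, our proof gives no value for $x_0(l,k)$, because of the compactness
argument in Lemma \ref{cycles}. How large is the least $n$ with $A(n)=l$ and
$B(n)=k$?

\item
The method depends on the freedom to vary the large prime factors of $n$. It
says nothing about the question, discussed in \cite{FLP}, of whether $k!$ is a
value of $\sigma$ for all large $k$.
\end{enumerate}

\bigskip

{\bf Remark.}
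Theorem \ref{thm2} holds whether or not Carmichael's conjecture is true. It
shows that the set of pairs $(A(n),B(n))$ with both entries positive is exactly
the product of the set of positive values of $A$ and the set of positive values
of $B$.

\end{document}
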